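# Polynomial Higgs fields and convex polygons in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dumas and Wolf constructed a homeomorphism between polynomial cubic differentials of degree $d$ and convex $(d+3)$-gons in $\mathbb{RP}^2$. We extend this correspondence to every rank: for each fixed principal part, the polynomial $\mathrm{SL}_n\mathbb R$ Hitchin section over $\mathbb C$ is real-analytically diffeomorphic to the space of convex $(n+d)$-gons in $\mathbb{RP}^{n-1}$. For $n\ge3$, polynomial $n$-differentials map to this space by a proper real-analytic immersion. In particular the Dumas–Wolf map is a real-analytic diffeomorphism, which proves their diffeomorphism conjecture. We also prove their fence conjecture.

## 1. Introduction

### Previous results

Dumas and Wolf [DW, Theorems A and 8.1] proved that affine spheres give a homeomorphism $\alpha$ from monic centered polynomial cubic differentials of degree $d$ to projective classes of labelled convex $(d+3)$-gons. They conjectured that $\alpha$ is a diffeomorphism [DW, Conjecture 9.3]. Their *fence conjecture* [DW, Conjecture 9.2] says that, for a polygon with at least five vertices, the Pick differential has no zero in a triangle spanned by three consecutive vertices.

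Analogous homeomorphisms are known for some groups of rank at most two.

- For $\mathrm{SL}_2\mathbb R$, Han–Tam–Treibergs–Wan [HTTW] obtained ideal polygons. Gupta [G] obtained a homeomorphism after fixing the principal part of the Hopf differential.
- Nie [Ni] extended [DW] to meromorphic cubic differentials on other surfaces.
- Tamburelli and Wolf [TW] treated quartic differentials and $\mathrm{Sp}_4\mathbb R$.

For general $n$, [TW, Question A] asks for the existence and a description of harmonic maps $\mathbb C\to \mathrm{SL}_n\mathbb R/\mathrm{SO}_n$ with given polynomial differentials. Li and Mochizuki [LM] proved existence and uniqueness in the cases considered here. Wild nonabelian Hodge theory [BB] relates the ambient complex moduli spaces; see also [FN]. To my knowledge, the image of the Hitchin section has not been determined in general rank, and both conjectures above have remained open.

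### New results

Fix $n\ge2$ and $d\ge1$. Put $N=n+d$, $g=\gcd(n,d)$ and $\omega=e^{2\pi i/n}$.

A *convex $N$-gon* in $\mathbb{RP}^{n-1}$ is given by vectors $v_1,\dots,v_N\in\mathbb R^n$ with $\det(v_{j_1},\dots,v_{j_n})>0$ whenever $j_1<\dots<j_n$. Let $\mathcal P_{n,N}$ be the space of such tuples modulo $\mathrm{SL}_n\mathbb R$ and positive rescaling of each vector. For $n=3$ this is the target of $\alpha$.

Let $\mathcal Q$ be the complex affine space of polynomials
$$P(\lambda,z)=\lambda^n-z^d-\sum_{k=2}^n\ \sum_{0\le m<kd/n}c_{k,m}z^m\lambda^{n-k}.$$
Each $P$ is the characteristic polynomial of a Higgs field in the Hitchin section. It determines a harmonic map $H_P:\mathbb C\to X=\mathrm{SL}_n\mathbb R/\mathrm{SO}_n$ (§2).

Give $c_{k,m}$ the weight $kd-nm$. On the universal cover of a punctured neighbourhood of infinity, the roots of $P$ are
$$\lambda_j=\sum_{p\in\frac1n\mathbb Z,\ p\le N/n}\ell_{j,p}\,z^{p-1},\qquad \ell_{j,N/n}=\omega^{-j}\qquad(j\in\mathbb Z).\tag{1}$$
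Here $\ell_{j,p}$ is a weighted homogeneous polynomial of weight $N-np$ in the $c_{k,m}$. We have $\lambda_{j+n}=\lambda_j$, $\lambda_{j+N}(e^{2\pi i}z)=\lambda_j(z)$ and $\sum_{j=1}^n\lambda_j=0$. So the residues $r_j=\ell_{j,0}$ are $g$-periodic with sum zero.

The *principal part* $\Pi(P)$ consists of the coefficients of weight less than $N$ together with $(\operatorname{Re}r_j)$. It records the unbounded terms of $\operatorname{Re}\int\lambda_j\,dz$. It lies in the real vector space $\mathcal A=\{\text{coefficients of weight}<N\}\times\mathbb R^{g-1}$.

**Theorem A.** *Each $P\in\mathcal Q$ determines a convex polygon $\mathbf p(P)\in\mathcal P_{n,N}$, and $H_P$ is asymptotic to the $N$ flats determined by $n$ cyclically consecutive vertices. The map*
$$(\Pi,\mathbf p):\mathcal Q\longrightarrow\mathcal A\times\mathcal P_{n,N}$$
*is a real-analytic diffeomorphism.*

Let $\mathcal C_d\cong\mathbb C^{d-1}$ be the space of monic polynomials $q$ of degree $d$ whose roots sum to zero. For $n\ge3$ and $P=\lambda^n-q$, the map $H_P$ is a minimal immersion. In general $\Pi$ is not constant on this family.

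**Theorem B.** *For every $n\ge3$, the map $\mathcal C_d\to\mathcal P_{n,N}$, $q\mapsto\mathbf p(\lambda^n-q)$, is a proper real-analytic immersion.*

**Corollary C.** *The Dumas–Wolf map $\alpha$ is a real-analytic diffeomorphism.*

We do not claim that the map in Theorem B is injective for all $n$.

The last result concerns an arbitrary properly convex domain $\Omega\subset\mathbb{RP}^2$. Given $x\in\Omega$, use $\mathrm{SL}_3\mathbb R$ to arrange that the point of the affine sphere over $x$ is $(0,0,1)$, with horizontal tangent plane and standard Blaschke metric there. Call $\{x_3=1\}\cong\mathbb C$ the *normalized chart* at $x$.

**Theorem D.** *Suppose the Pick differential of $\Omega$ vanishes to order at least $k\ge1$ at $x$, and put $M=k+3$. In the normalized chart, either $\Omega$ is a regular $M$-gon centered at $0$, or*
$$\big\{|\zeta|\le\cos^{1/2}(\pi/M)\big\}\subset\Omega\subset\big\{|\zeta|<\cos^{-1/2}(\pi/M)\big\}.$$
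*Consequently the fence conjecture holds.*

### Two facts about positivity

**(P1)** The space $\mathcal P_{n,N}$ is real-analytically diffeomorphic to $\mathbb R^{(n-1)(d-1)}$. Indeed, the positive Grassmannian is the space of totally positive $n\times d$ matrices, and the logarithms of the $nd$ initial minors identify it with $\mathbb R^{nd}$ [FZ]. Rescaling the vectors acts by an $(N-1)$-dimensional group of translations.

**(P2)** If a real $n\times N$ matrix has nonnegative maximal minors and its $N$ cyclically consecutive maximal minors are nonzero, then all its maximal minors are positive. This is the top-cell case of the theorem that a positroid is determined by its Grassmann necklace [Po, §§16–17], [Oh].

Throughout, $C$ and $\epsilon$ denote positive constants that may change from line to line.

## 2. Harmonic metrics

Let $E=\mathcal O_{\mathbb C}[\lambda]/(P)$, with frame $1,\lambda,\dots,\lambda^{n-1}$, and let $\varphi$ be multiplication by $\lambda$. The pairing
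$$(a,b)=\sum_{P(\lambda,z)=0}\operatorname{Res}\frac{ab\,d\lambda}{P}$$
is holomorphic and symmetric, and $\varphi$ is symmetric for it. It is nondegenerate, because its Gram matrix is anti-triangular with ones on the antidiagonal.

A Hermitian metric $h$ is *compatible* if $h(a,b)=(a,\kappa b)$ for an antilinear involution $\kappa$. It is *harmonic* if
$$D=\nabla+\Psi,\qquad \Psi=\varphi\,dz+\varphi^*d\bar z,$$
is flat, where $\nabla$ is the Chern connection.

We use [LM, Theorem 1.9]. It states that a generically regular semisimple Higgs bundle with a nondegenerate symmetric pairing on a punctured compact surface, wild and regular semisimple at each puncture, has a unique compatible harmonic metric. The hypotheses hold here because $P$ is a polynomial and $|z(\lambda_j-\lambda_k)|\to\infty$ for $j\not\equiv k \pmod n$. Call this metric $h_P$.

The connection $D$ preserves $\kappa$ and the volume form of the pairing. The real flat sections therefore form a space $V\cong\mathbb R^n$, on which $h_P(z)$ is a Euclidean metric $H(z)$ of determinant one. This is the harmonic map $H=H_P$. In a flat frame, $\varphi=-\frac12H^{-1}H_z$.

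We need a uniform version of the decoupling estimate of [MS].

**Lemma 1.** *Let $\Lambda=\operatorname{diag}(\mu_1,\dots,\mu_n)$ be holomorphic on $\{|w|<R\}$, $R\ge1$, with $|\mu_a|\le\delta^{-1}$ and $|\mu_a-\mu_b|\ge\delta$ for $a\neq b$. Let $K$ be the matrix of a harmonic metric for $\Lambda\,dw$, with $KK^T=I$. Then $K-I$ and its derivatives of order at most $m$ are bounded at $0$ by $Ce^{-\epsilon R}$, where $C,\epsilon$ depend only on $n,\delta,m$.*

*Proof.* The equation is $(K^{-1}K_w)_{\bar w}=[\Lambda,K^{-1}\bar\Lambda K]$. Put $\tau=\operatorname{tr}K-n$. In a unitary eigenbasis of $K$ with eigenvalues $k_1\ge\dots\ge k_n$, the equation gives
$$\tau_{w\bar w}=|K^{-1/2}K_w|^2+G,\qquad G=\sum_{a,b}|\Lambda_{ab}|^2\frac{(k_a-k_b)^2}{k_b}.\tag{2}$$
Since $KK^T=I$, we have $k_ak_{n+1-a}=1$, so $\tau=\sum_{k_a>1}(k_a-1)^2/k_a$.

If $k_l>1$, the first $l$ eigenvectors span an isotropic subspace for the standard bilinear form. The invariant subspaces of $\bar\Lambda$ are coordinate subspaces, and no nonzero one is isotropic. By compactness, $\sum_{a\le l<b}|\Lambda_{ab}|^2\ge\epsilon$. Hence
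$$k_l\le k_{l+1}+C\sqrt{Gk_{l+1}}\qquad\text{whenever }k_l>1.$$
Iterate this, starting from the first eigenvalue that is at most $1$. We get $k_1-1\le C\sqrt G$ if $G\le1$, and $k_1\le CG^{1-2^{-n}}$ if $G\ge1$. Thus $\Delta\tau\ge\epsilon(\tau+\tau^p)$ for some $p>1$.

The Keller–Osserman estimate gives $\tau\le C$ on $|w|\le R-\frac14$. Comparison with the radial solution of $\Delta f=\epsilon f$ then gives $\tau\le Ce^{-\epsilon R}$ on $|w|\le\frac12$.

Integrating (2) against a cutoff shows that $K^{-1}K_w$ is exponentially small in $L^2$ on a smaller disc. Its $\bar w$-derivative is $O(|K-I|)$. Interior estimates for $\bar\partial$ and bootstrapping give the remaining bounds. ∎

### The connection near infinity

Put
$$\|P\|=\max|c_{k,m}|^{n/(kd-nm)},\qquad \rho=\max(1,\|P\|),\qquad w=\tfrac nN z^{N/n}.$$
By homogeneity there is $A=A(n,d)$ such that (1) converges for $|z|\ge A\rho$, with $\lambda_j=\omega^{-j}z^{d/n}\big(1+O((\rho/|z|)^{1/n})\big)$. We enlarge $A$ when needed.

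Let $e_j$ be the section of $E$ that vanishes at the other roots and has value
$$\sqrt{\partial_\lambda P(\lambda_j)}\sim\sqrt n\,e^{-\pi ij(n-1)/n}z^{d(n-1)/(2n)}$$
at $\lambda_j$. Any $n$ consecutive $e_j$ form an eigenframe that is orthonormal for the pairing, and
$$e_{j+n}=(-1)^{n-1}e_j,\qquad e_{j+N}(e^{2\pi i}z)=(-1)^{n-1}e_j(z).\tag{3}$$
Orient $E$ so that $\det(e_j,\dots,e_{j+n-1})=1$. Define
$$a_j=2\operatorname{Re}\Big(r_j\log z+\sum_{p\ne0}\ell_{j,p}\frac{z^p}p\Big).$$

Let $K_P$ be the matrix of $h_P$ in the eigenframe. Apply Lemma 1 on the disc of radius $|w|/2$ about $w$. For $|z|\ge A\rho$ we obtain
$$D=d+\operatorname{diag}(da_k)+B,\qquad |K_P-I|+|B|\le Ce^{-\epsilon|w|}.\tag{4}$$
Here $B$ is measured against $|dw|$, and $C,\epsilon$ depend only on $n,d$. The higher derivatives of $K_P$ also decay exponentially.

**Lemma 2.** *The map $P\mapsto h_P$ is real-analytic into $C^3_{\rm loc}$. Near each $P_0$ there are $\epsilon,R>0$ such that $P\mapsto e^{\epsilon|w|}(K_P-I)$ is real-analytic into the Banach space of bounded $C^1$ functions of $w$ on $|z|\ge R$.*

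*Proof.* We first identify the bundles for $P$ near $P_0$. Use a cutoff to interpolate between the identity in the frame $(\lambda^k)$ on a large disc and the map $e_j(P_0)\mapsto e_j(P)$ near infinity. Replace the resulting map $G$ by $G(G^\dagger G)^{-1/2}$, where $\dagger$ is the adjoint for the pairings.

This gives identifications that preserve the pairings and are holomorphic in $P$. Under them, $\bar\partial_P-\bar\partial_{P_0}$ has fixed compact support. Near infinity, $\varphi_P=\sum\lambda_j(P)\pi_j$ with projections $\pi_j$ independent of $P$.

Give $\mathbb C$ the metric $(1+|z|^2)^{d/n}|dz|^2$, which has bounded geometry. Let $\varrho$ be a smooth positive function equal to $|w|$ near infinity. Let $Y^m=e^{-\epsilon\varrho}W^{m,2}$ be the weighted Sobolev space of endomorphisms $u$ that are $h_{P_0}$-self-adjoint and skew for the pairing. Each metric $h_{P_0}(e^u\cdot,\cdot)$ is compatible.

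Contract the curvature of the associated connection $D$ with the area form, multiply by $i$, and conjugate by $e^{u/2}$. The result $\mathcal F(P,u)$ is again self-adjoint and skew. For small $\epsilon$, the map $\mathcal F$ is real-analytic from a neighbourhood of $(P_0,0)$ in $\mathcal Q\times Y^6$ to $Y^4$. This follows from three facts:

- $W^{4,2}$ is a Banach algebra.
- $\varphi_Pdz$ is holomorphic in $P$, with values in forms whose derivatives are bounded.
- The commutators $[\pi_j,\pi_k^*]$ decay exponentially with all derivatives.

The $u$-derivative of $\mathcal F$ at $(P_0,0)$ is a nonzero constant times the usual operator
$$L=\nabla^*\nabla+(\operatorname{ad}\Psi)^*\operatorname{ad}\Psi.$$
A skew $u$ has zero diagonal in the eigenframe, so $|[\Psi,u]|\ge C^{-1}|u|$ outside a compact set. With the Poincaré inequality on a large disc, this gives $\langle Lu,u\rangle\ge C^{-1}\|u\|_{W^{1,2}}^2$. Hence $L:W^{6,2}\to W^{4,2}$ is invertible.

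The operator $e^{\epsilon\varrho}Le^{-\epsilon\varrho}$ differs from $L$ by $O(\epsilon)$. So $L:Y^6\to Y^4$ is invertible for small $\epsilon$.

The analytic implicit function theorem gives an analytic family of compatible harmonic metrics. By uniqueness it is $h_P$. Sobolev embedding finishes the proof. ∎

## 3. The polygon

The vertices will be subdominant flat sections, in the spirit of [Si, GMN].

Suppose that along a path parametrized by $[0,L)$, $L\le\infty$, the connection is $d+\operatorname{diag}(da_k)+B$. Suppose also that $a_j'\ge a_k'$ for all $k$, and that $\beta=\int|B|<\infty$. Consider
$$y(t)=e_j+\int_t^L\operatorname{diag}\big(e^{(a_j-a_k)(t)-(a_j-a_k)(t')}\big)B(t')y(t')\,dt'.\tag{5}$$
The diagonal factor has norm at most one. Iteration therefore gives a unique bounded solution, with $|y-e_j|\le e^\beta-1$, and $e^{-a_j}y$ is flat.

If $L=\infty$ and $a_j'-a_k'\ge\epsilon$ for $k\not\equiv j$, then every flat section $s$ with $e^{a_j}s$ bounded is a multiple of this one. Indeed, $e^{a_j}s$ then satisfies (5) with a multiple of $e_j$ in place of $e_j$.

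**Lemma 3.** *There are unique $s_j\in V$, $j\in\mathbb Z$, such that, in the eigenframe,*
$$e^{a_j}s_j=e_j+O(e^{-\epsilon|w|})\qquad\text{for }|z|\ge A\rho,\quad|\arg w-2\pi j/n|\le\pi.\tag{6}$$
*The constants depend only on $n,d$. The $s_j$ are real-analytic in $P$. The first $P$-derivatives of the error term also decay exponentially in $|w|$.*

*Proof.* Take $j=0$ to simplify notation. Define $s_0$ by (5) along the positive real $w$-axis. By (4), $\kappa s_0$ has the same asymptotics there, so $s_0$ is real.

Let $0\le\arg w\le\pi$; the other case is symmetric. Starting at $w$, travel a distance $4|w|$ in direction $e^{i\pi/(2n)}$. Then travel in direction $e^{-i\pi/(2n)}$ to the real axis, and follow that axis to infinity.

This unit-speed path satisfies $|\gamma(t)|\ge\epsilon(|w|+t)$. For $A$ large, $a_0'-a_k'\ge\epsilon$ along it when $k\not\equiv0$. By (4), $\beta\le Ce^{-\epsilon|w|}$. The flat section given by (5) agrees with $s_0$ on the last leg, so it is $s_0$. This proves (6).

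Now complexify the real coordinates of $P$ near $P_0$. By Lemma 2, $B$ extends holomorphically with a uniform exponential bound. The $a_k$ extend too, and $\operatorname{Re}(a_0'-a_k')\ge0$ persists on these paths for large $|w|$. So the iteration converges uniformly. This gives analyticity, and Cauchy's estimates give the derivative bound. ∎

On the sector
$$S_j=\{\pi-2\pi/n\le\arg w-2\pi j/n\le\pi\},$$
(6) holds for all of $s_j,\dots,s_{j+n-1}$. Thus
$$H(e^{a_k}s_k,e^{a_l}s_l)=\delta_{kl}+O(e^{-\epsilon|w|})\qquad\text{on }S_j,\quad j\le k,l<j+n.\tag{7}$$
Any $N$ consecutive sectors cover a neighbourhood of infinity. This proves the assertion about flats in Theorem A.

Letting $w\to\infty$ and using (3), we obtain
$$\det(s_j,\dots,s_{j+n-1})=1,\qquad s_{j+N}=(-1)^{n-1}e^{4\pi\operatorname{Im}r_j}s_j.\tag{8}$$

**Proposition 4.** *For every $P\in\mathcal Q$, the tuple $(s_1,\dots,s_N)$ is a convex polygon.*

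*Proof.* The set of $P$ for which this holds is open. By (8) and (P2) it is closed. So it suffices to treat $P_*=\lambda^n-z^d$.

Let $\zeta=e^{2\pi i/N}$ and $(\Theta a)(\lambda,z)=\zeta^{-(n-1)/2}a(\zeta\lambda,\zeta^{-1}z)$. This symmetry preserves the pairing and $\varphi\,dz$. By uniqueness it preserves $h$ and $D$.

Substitution gives $\Theta e_j=e_{j+1}$ and $a_j(\zeta^{-1}z)=a_{j+1}(z)$, so $\Theta s_j=s_{j+1}$. On the fibre at $0$ we have $\Theta\lambda^k=\zeta^{k-(n-1)/2}\lambda^k$. Vandermonde's formula gives
$$\det(s_{j_1},\dots,s_{j_n})=c\prod_{a<b}\sin\frac{\pi(j_b-j_a)}N$$
for a constant $c$, and $c>0$ by (8). This is the cyclically symmetric positive point studied in [K]. ∎

Define $\mathbf p(P)=[s_1,\dots,s_N]$. It is real-analytic by Lemma 3.

## 4. Proof of Theorem A

The coefficient $c_{k,m}$ has weight at least $N$ exactly when $n(m+1)\le(k-1)d$. So these coefficients correspond to the interior lattice points of an $n\times d$ rectangle on or below its diagonal. There are $g-1$ points on the diagonal. Hence
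$$\dim_{\mathbb R}\mathcal Q-\dim_{\mathbb R}\mathcal A=(n-1)(d-1).$$
By (P1), the target of $(\Pi,\mathbf p)$ is a Euclidean space of the same dimension as $\mathcal Q$. It suffices to show that the map is a proper immersion, since it is then a covering.

### Immersion

Let $\dot P$ lie in the kernel of the differential. We can choose the unimodular identifications $V\cong\mathbb R^n$ along the variation so that $\dot s_j=\chi_js_j$ for constants $\chi_j$.

Since $\dot\Pi=0$, each $\dot a_k$ is bounded on each sector. Differentiating (7) gives
$$\dot H(e^{a_k}s_k,e^{a_l}s_l)=-2(\dot a_k+\chi_k)\delta_{kl}+o(1).$$
So the Jacobi field $J=H^{-1}\dot H$ is bounded on $\mathbb C$.

As $X$ is nonpositively curved, $\frac12\Delta|J|^2\ge|\nabla J|^2$. A bounded subharmonic function on $\mathbb C$ is constant, so $\nabla J=0$. In a flat frame,
$$\dot\varphi=-\tfrac12\nabla_zJ+\tfrac12[\varphi,J]=\tfrac12[\varphi,J].$$
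The characteristic polynomial of $\varphi$ is therefore stationary, that is, $\dot P=0$.

### Properness

We use an energy comparison, as in [W], but here the energy is infinite and must be renormalized.

Suppose that, along a sequence, $\Pi(P)$ and $\mathbf p(P)$ converge while $\rho=\|P\|\to\infty$. Put $T=\rho^{N/n}$. Bounds below are uniform along the sequence unless stated otherwise, and indices lie in a fixed finite range.

**Step 1: normalizing the vertices.** Choose identifications $V\cong\mathbb R^n$ so that $s_j=e^{x_j}v_j$. Here $(v_1,\dots,v_N)$ converges to a tuple with positive minors, and $v_{j+N}=(-1)^{n-1}v_j$.

By (8), the sums $x_j+\dots+x_{j+n-1}$ are bounded, hence so is $x_{j+n}-x_j$. Therefore $4\pi n\operatorname{Im}r_j=x_{j+nN}-x_j$ is bounded. Since $\Pi(P)$ is bounded,
$$\ell_{j,p}=O(1)\qquad\text{for all }p\ge0.\tag{9}$$

Both $x_{j+n}-x_j$ and $x_{j+N}-x_j$ are bounded, so $x_{j+g}-x_j$ is bounded. Thus there is a $g$-periodic sequence $b_j$ with sum zero such that $x_j+b_j=O(1)$. The vectors $s_j'=e^{b_j}s_j$ are bounded and still satisfy (8).

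We claim that $b_j=O(T)$. On the circle $|z|=A\rho$ we have $a_j=O(T)$. By (6), each $s_j$ has norm at most $e^{CT}$ at some point of this circle. By (4), the same holds at every point of it. So all minors of $(s_1,\dots,s_N)$ are at most $e^{CT}$.

Apply this to the index set $(\{1,\dots,n\}\setminus\{k\})\cup\{n+l\}$ with $1\le k,l\le g$. It gives $b_k-b_l\le CT$, which proves the claim.

**Step 2: a comparison map.** Let $a_k^0$ and $\lambda_k^0$ be the parts of $a_k$ and $\lambda_k$ with $p\ge0$. Let $F_j(z)\in X$ be the metric for which the vectors $e^{a_k^0}s_k'$, $j\le k<j+n$, are orthonormal.

By (8) and Cramer's rule,
$$s_{j+n}'=(-1)^{n-1}s_j'+\sum_{j<k<j+n}O(1)\,s_k'.$$
Within angle $\pi/(2n)$ of the common edge $\arg w=2\pi j/n+\pi$ of $S_j$ and $S_{j+1}$, we have $a_j^0-a_k^0\le-\epsilon|w|$ for $k\not\equiv j$. By (9), this holds outside a fixed disc $|z|\le R_0$. So $F_j$ and $F_{j+1}$ are $O(e^{-\epsilon|w|})$-close in $C^1$ there.

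Interpolate between them with an angular cutoff. By (8), the result is single-valued on $|z|\ge R_0$. Its boundary values are bounded in $C^1$, so it extends over the disc with bounded Lipschitz constant. Call the resulting map $H^0:\mathbb C\to X$.

Normalize the metric of $X$ so that the flat $\{\operatorname{diag}(e^{-2t_k})\}$ has metric $\sum dt_k^2$. Put $\sigma=\sum_{k=1}^n|\lambda_k|^2$ and $\sigma^0=\sum_{k=1}^n|\lambda_k^0|^2$. Schur's inequality and the construction of $H^0$ give
$$|dH|^2=4|\varphi|^2\ge4\sigma,\qquad \int_{|z|<R}|dH^0|^2\le4\int_{R_0<|z|<R}\sigma^0+C.\tag{10}$$

**Step 3: the boundary term.** Energy is convex along the geodesic homotopy from $H$ to $H^0$, and $H$ is harmonic. With $Y=\exp_H^{-1}H^0$, this gives
$$\tfrac12\int_{|z|<R}|dH|^2\le\tfrac12\int_{|z|<R}|dH^0|^2-\oint_{|z|=R}\langle\partial_RH,Y\rangle\,ds.\tag{11}$$

Fix $P$ and let $R\to\infty$. By (4) and (6), the last term, including its sign, equals
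$$\int_0^{2\pi}\sum_{k=1}^n(a_k-a_k^0-b_k)\,R\,\partial_Ra_k\,d\theta+o(1).$$
The integrand is single-valued, so we may average over $n$ turns. By Fourier orthogonality the limit is
$$I=-4\pi\operatorname{Re}\sum_{k=1}^n\Big(b_kr_k+\sum_{0<p\le N/n}\frac{\ell_{k,p}\,\ell_{k,-p}}p\Big).$$

We claim that $I=o(T^2)$ along the sequence.

- By Step 1, $b_kr_k=O(T)$.
- Homogeneity gives $\ell_{k,-p}=O(T\rho^p)$. With (9), the terms with $p<N/n$ are $o(T^2)$.
- The function $\sum_k\lambda_k^2$ is a polynomial, so its $z^{-2}$ coefficient $\sum_k\sum_{|p|\le N/n}\ell_{k,p}\ell_{k,-p}$ vanishes. Hence the sum of the terms with $p=N/n$ is also $o(T^2)$.

**Step 4: the contradiction.** By Parseval's identity, the mean of $\sigma$ on each circle of radius at least $A\rho$ is at least the mean of $\sigma^0$. So (9), (10) and (11) give
$$\int_{|z|<A\rho}\sigma\le\int_{|z|<A\rho}n|z|^{2d/n}+o(T^2).$$

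The rescaled polynomials $\rho^{-d}P(\rho^{d/n}\lambda,\rho z)$ have norm one. A subsequence converges to some $\tilde P\in\mathcal Q$ with $\|\tilde P\|=1$ and
$$\int_{|z|<A}\tilde\sigma\le\int_{|z|<A}n|z|^{2d/n}.\tag{12}$$

Let $z_1,\dots,z_d$ be the zeros of the monic polynomial $\tilde q=-\tilde P(0,\cdot)$. The AM–GM inequality, Jensen's inequality and Jensen's formula give
$$\operatorname*{mean}_{|z|=R}\tilde\sigma\ \ge\ n\operatorname*{mean}_{|z|=R}|\tilde q|^{2/n}\ \ge\ n\prod_l\max(R,|z_l|)^{2/n}\ \ge\ nR^{2d/n}.$$
By (12), equality holds for all $0<R<A$. So $\tilde q=z^d$, and all roots of $\tilde P$ have modulus $|z|^{d/n}$ near $z=0$.

The coefficient of $\lambda^{n-k}$ is then $O(|z|^{kd/n})$ at $0$. This forces $\tilde c_{k,m}=0$ for all $m<kd/n$, contradicting $\|\tilde P\|=1$. Theorem A is proved. ∎

## 5. Proofs of Theorem B and Corollary C

Let $n\ge3$ and $P=\lambda^n-q$. The map $a(\lambda)\mapsto\omega^{-(n-1)/2}a(\omega\lambda)$ preserves the pairing and conjugates $\varphi$ to $\omega\varphi$. By uniqueness it preserves $h$. So $h=\operatorname{diag}(e^{u_0},\dots,e^{u_{n-1}})$ in the frame $(\lambda^k)$, and compatibility gives $u_k+u_{n-1-k}=0$.

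This frame gives an orthogonal $\mathbb Z/n$-grading of $\operatorname{End}E$, preserved by $\nabla$. The fields $\varphi$ and $\varphi^*$ have degrees $1$ and $-1$.

### Immersion

We use a Bochner argument of the kind introduced by Labourie [La] for closed surfaces, and extended in [LZ] to integrable variations on open surfaces. Our variations may be unbounded.

Let $\dot q$ lie in the kernel of the differential. Identify $V$ with $\mathbb R^n$ along the variation so that the vertices are projectively stationary. Let $G(z):\mathbb C^n\to E_z$ be evaluation of flat sections, written in the frame $(\lambda^k)$, and put $\xi=\dot GG^{-1}=\sum\xi_m$, with $\xi_m$ of degree $m$. Then
$$D\xi=-\dot D,\qquad \dot s_j=\xi s_j+\chi_js_j$$
for constants $\chi_j$.

The $(1,0)$-part of $\dot D$ has components only in degrees $0$ and $1$. Its $(0,1)$-part has degree $-1$. Since $n\ge3$,
$$\nabla_{\bar z}\xi_1=-[\varphi^*,\xi_2],\qquad \nabla_z\xi_2=-[\varphi,\xi_1],\qquad \nabla_z\xi_1+[\varphi,\xi_0]=-\dot\varphi.\tag{13}$$
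The first two equations give, for the Hermitian product on $\operatorname{End}E$,
$$\partial_{\bar z}\langle[\varphi,\xi_1],\xi_2\rangle=-|[\varphi^*,\xi_2]|^2-|[\varphi,\xi_1]|^2.\tag{14}$$

Here $e_j=n^{-1/2}\sum_k\lambda_j^{(n-1)/2-k}\lambda^k$. So $\dot e_j=Ze_j$, where
$$Z=\frac{\dot q}{nq}\operatorname{diag}\Big(\frac{n-1}2-k\Big)$$
has degree $0$. Differentiating (6) shows that on each sector, in the eigenframe,
$$\xi-Z=-\operatorname{diag}(\dot a_j+\chi_j)+O(e^{-\epsilon|w|}).$$
The diagonal term has polynomial growth and commutes with $\varphi$. So does each of its graded components. Hence $\xi_1,\xi_2$ have polynomial growth, and $[\varphi,\xi_1]$ decays exponentially.

Integrating (14) over large discs gives $[\varphi,\xi_1]=[\varphi^*,\xi_2]=0$. The centralizer of the companion matrix $\varphi$ is spanned by $1,\varphi,\dots,\varphi^{n-1}$, so $\xi_1=v\varphi$ for a function $v$. By (13), $v$ is entire, and hence it is a polynomial.

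Multiply the last equation of (13) by $\varphi^{n-1}$ and take the trace:
$$-\dot q=nv'q+vq'.$$
If $v\ne0$, the right side has degree $\deg v+d-1\ge d-1$. But $\deg\dot q\le d-2$. So $v=0$ and $\dot q=0$.

### Properness

Our constructions are natural under affine changes of $z$, so they apply to every nonconstant polynomial $q$. We regard its vertices as lines of flat sections, or as lines in the fibre $E_0=\mathbb C^n$.

The *flat metric* $|q|^{2/n}|dz|^2$ is complete and CAT(0). Let $\delta(z)$ be the flat distance to the zeros of $q$. Lemma 1, in the coordinate $\int q^{1/n}dz$, gives
$$|K-I|+|B|\le Ce^{-\epsilon\delta}\qquad\text{where }\delta\ge1.\tag{15}$$
Here $B$ is measured in the flat metric, and the constants depend only on $n$.

**Lemma 5.** *Let polynomials $q_\nu$ of degree $d$ converge to a nonconstant polynomial $q$, possibly of lower degree. Then $h_{q_\nu}\to h_q$ in $C^1_{\rm loc}$. Along a subsequence, every vertex of $q$ is a limit of vertices of $q_\nu$.*

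*Proof.* The vector $u=(u_k)$ satisfies $u_{z\bar z}=\operatorname{grad}W_q(u)$, where
$$W_q(u)=\sum_{k=0}^{n-2}e^{u_{k+1}-u_k}+|q|^2e^{u_0-u_{n-1}}.$$
Convexity of $W_{q_\nu}$ gives, in the sense of distributions,
$$\tfrac14\Delta|u^\nu-u|\ge-|\operatorname{grad}W_{q_\nu}(u)-\operatorname{grad}W_q(u)|.$$
The right side tends to zero locally uniformly. By (15), $\limsup_\nu\sup_{|z|=R}|u^\nu-u|\to0$ as $R\to\infty$. The maximum principle gives locally uniform convergence, and the equation improves this to $C^1_{\rm loc}$.

Call a straight ray avoiding the zeros *admissible* if $\lambda_j\,dz/dt=e^{i\theta}$ along it, for some root $\lambda_j$ and some $|\theta|\le\pi/(2n)$. Equation (5) assigns a line of flat sections to such a ray. This line is a vertex. Indeed, in a coordinate making the polynomial monic, $dw/dt\to\omega^je^{i\theta}$. So the ray eventually lies in a sector $|\arg w-2\pi j'/n|<\pi/n$ with $j'\equiv j\pmod n$, and (6) identifies the line with that of $s_{j'}$.

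Fix a vertex $s_j$ of $q$ and a point $x$ far out on $\arg w=2\pi j/n$. Every admissible ray from $x$ for the root $\lambda_j$ stays in the sector with $j'=j$, and so gives $s_j$.

For $q_\nu$, choose $|\theta_\nu|\le\pi/(2n)$ so that the corresponding ray $\gamma_\nu$ from $x$ makes an angle of at least $\pi/(4nd)$ with the geodesics from $x$ to all zeros. This is possible because there are at most $d$ zeros. The CAT(0) law of cosines gives $\delta(\gamma_\nu(t))\ge\epsilon(1+t)$.

Pass to a subsequence on which $\theta_\nu$ converges. The coefficients in (5) then converge locally uniformly, and (15) bounds their tails uniformly. So the solutions converge at $x$, and by parallel transport they converge at $0$. ∎

Now let $q_\nu\in\mathcal C_d$ have convergent polygons. Normalize the harmonic maps $H_\nu$ so that the vertices converge in $\mathbb{RP}^{n-1}$. We show that $q_\nu$ has a bounded subsequence, and pass to subsequences freely.

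**The images of the zeros are bounded.** Let $x_\nu$ be a zero of $q_\nu$. Choose $t_\nu>0$ so that the largest coefficient of
$$\hat q_\nu(\zeta)=t_\nu^nq_\nu(x_\nu+t_\nu\zeta)$$
has modulus one. Then $\hat q_\nu\to\hat q$, where $\hat q\ne0$ and $\hat q(0)=0$. So $\hat q$ has at least $n+1$ vertices, and they are in general position by Proposition 4.

Consider the evaluation maps $\mathbb C^n\to E_0$ for $\hat q_\nu$. Their determinants have modulus one. By Lemma 5, they take $n+1$ lines converging to a projective frame to $n+1$ lines converging to a projective frame. So these maps and their inverses are bounded, and hence $H_\nu(x_\nu)$ is bounded in $X$.

The flat metric of $\hat q$ is complete. Thus flat balls of fixed radius about $x_\nu$ stay in a compact part of the $\zeta$-plane. By Lemma 5, $H_\nu$ is bounded on these balls too.

**The zeros form one cluster.** Label the zeros so that each pairwise flat distance is bounded or tends to infinity. This partitions them into clusters. Suppose there are at least two. Join a closest pair of zeros in different clusters by a geodesic $\gamma:[0,L]\to\mathbb C$, where $L\to\infty$.

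A zero in a third cluster has distance at least $L$ from both endpoints. Hence
$$\delta(\gamma(t))\ge\min(t,L-t)-C.$$
For a large fixed $t_0$, the segment $\gamma|_{[t_0,L-t_0]}$ is therefore straight, and $\int|B|$ over it is small by (15).

The largest $a_j'$ on this segment is at least $2\cos(\pi/n)\ge1$. So (5) gives a flat section whose norm decreases by a factor of at least $C^{-1}e^{L-2t_0}$. This contradicts the boundedness of $H_\nu(\gamma(t_0))$ and $H_\nu(\gamma(L-t_0))$.

Thus all zeros of $\hat q_\nu$ remain in a compact set, and $\deg\hat q=d$. Moreover $t_\nu\le1$, since $t_\nu^N$ is a coefficient of $\hat q_\nu$. So the zero set of $q_\nu$ has bounded Euclidean diameter. As $q_\nu$ is monic and centered, it is bounded. Theorem B is proved. ∎

### Proof of Corollary C

For $n=3$, the map in Theorem B is a proper local diffeomorphism between copies of $\mathbb R^{2d-2}$. So it is a real-analytic diffeomorphism. It remains to identify it with $\alpha$.

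The section $\lambda$ of $E$ is real. In the flat trivialization it defines a map $f:\mathbb C\to\mathbb R^3$. Put $e^U=2e^{u_2}$. Applying $D$ gives
$$f_{z\bar z}=\tfrac12e^Uf,\qquad f_{zz}=U_zf_z+2q\,e^{-U}f_{\bar z}.$$
These are the structure equations in [DW, §4] of an affine sphere with Pick differential $2q\,dz^3$. Its Blaschke metric is complete, since $e^U\sim2|q|^{2/3}$.

We have $f=(e_{j-1}+e_j+e_{j+1})/\sqrt3$. By (6), $[f]\to[s_j]$ along the ray $\arg z=2\pi j/N$. By [DW, Theorems 6.1 and 6.3], these limits are the vertices of the Dumas–Wolf polygon.

Hence $\alpha$ is our map, up to a cyclic shift of labels and the fixed rescaling of $z$ that makes $2q\,dz^3$ monic. ∎

## 6. Proof of Theorem D

We compare $\Omega$ with regular polygons by a nodal-domain argument of the classical Radó type.

In the normalized chart, the affine sphere is $f=-(\zeta,1)/u$. By the Cheng–Yau theorem (see [DW, §4] or [Lo]), $u$ is negative, strictly convex and real-analytic on $\Omega$. It extends continuously by zero to $\partial\Omega$ and satisfies $\det\operatorname{Hess}u=u^{-4}$. The normalization says that $u(0)=-1$, $du(0)=0$ and $\operatorname{Hess}u(0)=I$. In particular $\Omega$ is bounded in this chart.

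Differentiating $uf=-(\zeta,1)$ twice gives
$$f_{ab}=-\frac{u_af_b+u_bf_a}u-\frac{u_{ab}}uf.$$
So the Blaschke metric is $-u_{ab}/u$. The Pick form is a constant multiple of the covariant derivative of this metric for the induced connection. That derivative is
$$-\frac{uu_{abc}+u_au_{bc}+u_bu_{ac}+u_cu_{ab}}{u^2}=-\frac{(u^2)_{abc}}{2u^2}.$$
Our hypothesis is therefore equivalent to
$$u^2=1-|\zeta|^2+O(|\zeta|^M).\tag{16}$$

Let $\Omega'$ be a regular $M$-gon in the normalized chart at its center, rotated arbitrarily, and let $u'$ be its solution. Its Pick differential is invariant under a rotation of order $M$, so it vanishes to order at least $M-3$ at $0$. Thus $u'$ also satisfies (16).

Let $r$ and $R$ be the inradius and circumradius of $\Omega'$. The conormal map is an isometry onto the affine sphere of the dual cone [Lo], so the polar polygon of $\Omega'$ is also normalized. This gives $rR=1$. Since $r=R\cos(\pi/M)$, we get $r=\cos^{1/2}(\pi/M)$.

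Suppose $\Omega\ne\Omega'$. On $O=\Omega\cap\Omega'$, the function $\psi=u-u'$ is not identically zero. Subtracting the logarithms of the two Monge–Ampère equations gives
$$\sum\mathsf a^{ab}\psi_{ab}=\mathsf c\,\psi,\qquad \mathsf a>0,\quad \mathsf a(0)=I,\quad \mathsf c>0.$$
So $\psi$ has no positive local maximum and no negative local minimum in $O$.

The first nonzero Taylor term of $\psi$ at $0$ is a harmonic polynomial, of degree $m\ge M$ by (16). Hence there are $2m$ short segments from $0$ on which $\psi$ has alternating signs.

These segments lie in distinct components of $\{\psi\ne0\}$. Otherwise two of the same sign could be completed to a Jordan curve through $0$ enclosing a segment of the opposite sign. That would produce a forbidden interior extremum.

On the closure of each of these components, $|\psi|$ attains its maximum at a point of $\partial O$. By continuity of $\psi$ and convexity of $O$, the segment extends within its component to an arc ending at that point. The arcs are disjoint away from $0$, so their endpoints alternate in sign around $\partial O$. Therefore
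$$\{\psi<0\}\cap\partial O=\partial\Omega'\cap\Omega$$
has at least $M$ components.

Each of the $M$ closed edges of $\Omega'$ meets $\Omega$ in a convex set. It follows that every edge of $\Omega'$ meets $\Omega$, and that no vertex of $\Omega'$ lies in $\Omega$.

If $\Omega$ is not a regular $M$-gon centered at $0$, this applies to every rotation of $\Omega'$. Then $\Omega$ misses the circle of radius $R$ and meets every line at distance $r$ from $0$. So $\Omega\subset\{|\zeta|<R\}$, and every supporting line of $\Omega$ has distance greater than $r$ from $0$. This proves the two inclusions.

In particular, each segment in $\partial\Omega$ subtends at $0$ an angle less than $2\arccos(r/R)=2\pi/M$.

Finally, let $\Omega$ be a polygon with at least five vertices and let $x$ be a zero of its Pick differential. Take $k=1$ and $M=4$. Any two adjacent edges together subtend an angle less than $\pi$ at $x$. So $x$ lies outside the closed triangle they span. This is the fence conjecture. ∎
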